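\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\e}{\varepsilon}
\newcommand{\db}{\bar{\partial}}
\newcommand{\re}{\operatorname{Re}}

\title{Monopoles and Real K\"ahler Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the quotient of a compact K\"ahler surface by an anti-holomorphic involution that has a fixed point. We prove that its Seiberg--Witten invariants vanish when $b^+\geq 2$ and that its Bauer--Furuta invariants vanish when $b^+\geq 1$. This settles the Seiberg--Witten part of a problem going back to Donaldson and Akbulut, with no assumption on the topology of the non-empty real locus. Following the strategy of Iida--Taniguchi, we treat the surface as a double branched cover and control the invariant monopoles by a geometric structure on the cover.

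The method also shows that the quotient is symplectic only if it is rational or ruled, and that its signature is non-negative if its intersection form is even. All of these statements fail for anti-symplectic involutions: every elliptic surface $E(n)$ is the quotient of a simply connected symplectic $4$-manifold by such an involution with non-empty fixed set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Real Structures and Their Quotients}
A real structure on a complex manifold $X$ is an anti-holomorphic involution
\[
\tau\colon X\to X .
\]
Its fixed set $X_\R$ is called the real locus. By a \emph{real K\"ahler surface} we mean a compact connected K\"ahler surface with a real structure. Smooth projective surfaces defined over $\R$ are the main examples. The quotient
\[
Y=X/\tau
\]
is a closed smooth $4$-manifold, which we always orient so that $\pi\colon X\to Y$ preserves orientation. The map $\pi$ is a double cover branched along $X_\R$, and $b^+(Y)$ equals the geometric genus $p_g(X)$. For instance, the quotient of $\C P^2$ by complex conjugation is $S^4$.

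Donaldson \cite{Do90} drew attention to these quotients as a possible source of new smooth $4$-manifolds. The first examples to be identified were standard, among them the quotients of K3 surfaces and of many double planes \cite{Do90,Ak94,Fi96}. This led to the expectation, known as Akbulut's conjecture, that a simply connected quotient with $X_\R\neq\emptyset$ is a connected sum of copies of $\C P^2$, $\overline{\C P}^2$ and $S^2\times S^2$; see \cite{Ak94,Ki97}. Finashin--Shustin \cite{FS96} found spin quotients of positive signature, so this expectation cannot hold literally in the spin case. The question remained whether gauge theory detects any of these manifolds, that is, whether $Y$ can have a non-zero Seiberg--Witten invariant when $X_\R\neq\emptyset$.

The purpose of this paper is to show that it cannot. Our approach is modeled on the work of Iida--Taniguchi \cite{IT24} on branched covers with invariant symplectic structures. We state the applications first and describe the method in Section~\ref{intro theory}.

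\subsection{Applications to the quotient 4-manifolds}
Two general vanishing results have been known. Wang \cite{Wa95} proved that the Seiberg--Witten invariants of $Y$ vanish if $X_\R=\emptyset$, $K_X^2>0$ and $b^+(X)>3$. If $X_\R$ has an orientable component of genus $g\geq2$, then its image in $Y$ has self-intersection $4g-4$, and the vanishing follows from the adjunction inequality; see Cho--Joe \cite{CJ02}. Further results for orientable branch sets appear in \cite{RW00,CH03}. The adjunction argument says nothing about spheres, tori or non-orientable components, and to our knowledge the general case has remained open. We prove the following.

\begin{thm}\label{main vanishing}
Let $(X,\tau)$ be a real K\"ahler surface with $X_\R\neq\emptyset$ and $p_g(X)\geq1$. For every spin$^c$ structure $\s$ on $Y=X/\tau$, there are a Riemannian metric and a perturbation for which the Seiberg--Witten equations on $(Y,\s)$ have no solution. Consequently, all Bauer--Furuta invariants of $Y$ vanish, and if $p_g(X)\geq2$, all Seiberg--Witten invariants of $Y$ vanish.
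\end{thm}

A concrete class of examples comes from plane curves. Let $f$ be a real form of degree $2k$ defining a smooth curve in $\C P^2$. The curve and the region $\{f\leq0\}\subset\R P^2$ project to a closed surface in $S^4=\C P^2/\mathrm{conj}$, called an Arnold surface. Rokhlin's conjecture concerns the unknottedness of these surfaces; see \cite{Fi96}. The double cover of $S^4$ branched along the Arnold surface is the quotient of the double plane $\{w^2=f\}$, whose geometric genus is $(k-1)(k-2)/2$. Thus we obtain:

\begin{cor}
If $k\geq4$ and $f$ is positive somewhere on $\R P^2$, then the double cover of $S^4$ branched along the Arnold surface, oriented as above, has vanishing Seiberg--Witten invariants. \qed
\end{cor}

The quotient of a real K3 surface with $X_\R\neq\emptyset$ is a rational surface \cite{Do90}, so symplectic quotients do occur. We determine which symplectic manifolds can appear.

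\begin{thm}\label{main symplectic}
Let $(X,\tau)$ be a real K\"ahler surface with $X_\R\neq\emptyset$. If $Y$ has a symplectic form compatible with its orientation, then $p_g(X)=1$ and $Y$ is a rational or ruled surface, possibly blown up.
\end{thm}

\subsection{Topology of real surfaces}
The linear version of our argument gives a restriction on the real locus itself. We write $\sigma$ for the signature and $\chi$ for the Euler characteristic.

\begin{thm}\label{main signature}
Let $(X,\tau)$ be a real K\"ahler surface with $X_\R\neq\emptyset$. If the intersection form of $Y$ is even, for example if $Y$ is spin, then $\sigma(Y)\geq0$. Equivalently,
\[
\chi(X_\R)\leq\sigma(X).
\]
\end{thm}

In particular, the spin examples of Finashin--Shustin have no counterparts of negative signature, and $Y$ never has the intersection form of the K3 surface.

\begin{rem}
Theorems~\ref{main symplectic} and \ref{main signature} need a real point. An Enriques surface is the quotient of a K3 surface by a free anti-holomorphic involution \cite{Hi74b}. It is symplectic, and its form is even of signature $-8$. The orientation also matters. For a curve $C$ of genus at least $2$, the exchange of factors is a real structure on $C\times\overline{C}$, and the quotient is the K\"ahler surface $\operatorname{Sym}^2C$ with reversed orientation. We make no claim here about connected sum decompositions of $Y$.
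\end{rem}

\subsection{Monopoles on branched covers}\label{intro theory}
Iida--Taniguchi \cite{IT24}, building on the equivariant theory of Baraglia--Hekmati \cite{BH24}, combine two ideas. The first is their rank one theorem: the localized $\Z_2$-equivariant Floer cohomology of the double cover of $S^3$ branched along a knot is the same as for the unknot. In other words, the invariant monopoles on the cover see the base and forget the branch set. The second idea is to determine the invariant monopoles by means of a symplectic form on the cover that is compatible with the covering transformation.

We use the same two ideas, but now the base is the unknown. The branch set may be non-orientable, so a spin$^c$ structure on $Y$ need not lift to an invariant one on $X$. For this reason we do not invoke the results of \cite{IT24}. We prove instead the following analytic form of the first idea, which requires no complex structure.

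\begin{thm}\label{main comparison}
Let $\tau$ be an orientation-preserving isometric involution of a closed connected oriented Riemannian $4$-manifold $X$, whose fixed set is a non-empty surface $\Sigma$. Let $r$ be the distance to $\Sigma$, and let $\mu$ be a $\tau$-invariant self-dual $2$-form. Suppose that the Seiberg--Witten equations on $(X/\tau,\s)$ have a solution for every metric and every perturbation. Then the $\mu$-perturbed equations on $(X\setminus\Sigma,\pi^*\s)$ have a $\tau$-invariant solution $(B,\phi)$ such that $\phi$ is bounded and
\[
\int_{X\setminus\Sigma}\left(|F_B|^2+|\nabla_B\phi|^2+\frac{|\phi|^2}{r^2}\right)<\infty .
\]
\end{thm}

For the second idea, we take $\mu$ to be the real part of a holomorphic $2$-form $\eta$, as in Witten's computation for K\"ahler surfaces \cite{Wi94}. The equations then force $|\phi|^2\geq2|\eta|$. Since $r^{-2}$ is not integrable in codimension two, $\eta$ has to vanish along $X_\R$, and hence everywhere.

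\begin{rem}
Passing to the K\"ahler cover is also the method of Wang \cite{Wa95} in the unbranched case. Rounding a cone angle while keeping the scalar curvature under control is a familiar technique; see \cite{LM19}, and see \cite{Le15} for the Seiberg--Witten equations on orbifolds with codimension-two singularities. The weighted estimate for $\phi$ is a Hardy inequality of the kind used for $\Z/2$ harmonic spinors \cite{Ta14}. The proof of Theorem~\ref{main signature} uses Hitchin's description of harmonic spinors on K\"ahler manifolds \cite{Hi74a}.
\end{rem}

\subsection{Anti-invariant symplectic structures on branched covers}
We end the introduction with a result in symplectic topology. The same vanishing problem has been studied for anti-symplectic involutions \cite{CJ02,CH03}. In that setting the answer is different.

\begin{thm}\label{main example}
For every $n\geq1$, there is a closed simply connected symplectic $4$-manifold $(X_n,\omega)$ with an involution $\tau$ such that $\tau^*\omega=-\omega$, the fixed set consists of two tori, and $X_n/\tau$ is diffeomorphic to the elliptic surface $E(n)$, preserving orientation.
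\end{thm}

Taking $n=2$, we see that Theorems~\ref{main vanishing}, \ref{main symplectic} and \ref{main signature}, as well as Akbulut's conjecture, are false in the symplectic category.

\section{Metrics and spin$^c$ structures on branched covering spaces}\label{sec metrics}

\subsection{Preliminaries}
In this section and the next, $(X,g)$, $\tau$, $\Sigma$ and $r$ are as in Theorem~\ref{main comparison}. The surface $\Sigma$ is totally geodesic, and may be disconnected or non-orientable. We put
\[
Y=X/\tau,\qquad X^\circ=X\setminus\Sigma,\qquad Y^\circ=X^\circ/\tau,
\]
and write $g_0$ for the quotient metric on $Y^\circ$. We use the same symbol for an invariant object on $X^\circ$ and the corresponding object on $Y^\circ$. The letter $C$ denotes constants independent of the small parameters $\e$ and $\delta$.

The exponential map identifies a neighborhood of $\Sigma$ with a disk bundle in the normal bundle $N$, on which $\tau$ acts by $-1$. A local orthonormal frame gives polar coordinates $(r,\theta)$ on the fibers. The quotient $N/\pm1$ is again a Euclidean plane bundle, with polar coordinates $(r,\vartheta)$ where $\vartheta=2\theta$. This defines the smooth structure on $Y$. The more customary coordinates $(r^2,2\theta)$ give a diffeomorphic manifold, by a radial reparametrization.

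Fix a smooth function $\psi\colon\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\delta>0$, put $\psi_\delta=\psi(r/\delta)$. Then
\begin{equation}\label{cutoff}
\operatorname{supp}d\psi_\delta\subset\{\delta\leq r\leq2\delta\},\qquad
|d\psi_\delta|\leq \frac{C}{r},\qquad \operatorname{vol}\{r\leq2\delta\}\leq C\delta^2 .
\end{equation}

\subsection{Metrics on the quotient}
The metric $g_0$ has cone angle $\pi$ along $\Sigma$. Since this is less than $2\pi$, the singularity can be rounded with a uniform lower bound on the scalar curvature.

\begin{prop}\label{metrics}
There are smooth metrics $g_\e$ on $Y$, for $0<\e\leq\e_0$, with the following properties, where $\bar g=g_{\e_0}$:
\begin{itemize}
\item[(i)] $g_\e=g_0$ on $\{r\geq2\e\}$;
\item[(ii)] $C^{-1}\bar g\leq g_\e\leq C\bar g$, and the same holds for $g_0$ on $Y^\circ$;
\item[(iii)] the scalar curvature of $g_\e$ is at least $-C$.
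\end{itemize}
\end{prop}

\begin{proof}
Let $h$ be the metric on the total space of $N$ defined by the normal connection. If $a$ is the connection form in a local orthonormal frame, then
\[
h=g|_\Sigma+dr^2+r^2(d\theta+a)^2 .
\]
In Fermi coordinates, the only first order terms of $g$ in the normal directions come from the second fundamental form and the normal connection. The former is zero. Hence $k=g-h$ satisfies $|\nabla^jk|\leq Cr^{2-j}$ for $j=0,1,2$.

Let $g'_\e$ be $h+\psi_\e k$ near $\Sigma$ and $g$ elsewhere. These metrics are $\tau$-invariant, are bounded in $C^2$, and converge to $g$ in $C^0$. Their curvatures are therefore uniformly bounded. Moreover $g'_\e=g$ for $r\geq2\e$ and $g'_\e=h$ for $r\leq\e$.

Choose a smooth non-decreasing function $u\colon[0,\infty)\to[\frac12,1]$ equal to $\frac12$ near $0$ and to $1$ on $[\frac12,\infty)$. Put $u_\e(r)=u(r/\e)$. Define $g_\e$ to be the quotient of $g'_\e$ on $\{r\geq\e\}$, and
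\[
g_\e=g|_\Sigma+u_\e(r)^2dr^2+\frac{r^2}{4}(d\vartheta+2a)^2\qquad\text{on }\{r\leq\e\}.
\]
This expression is independent of the frame. Near $r=0$ the fiber metric is $\frac14(dr^2+r^2d\vartheta^2)$, so $g_\e$ is smooth on $Y$. Properties (i) and (ii) follow from the construction.

It remains to check (iii) on $\{r\leq\e\}$. There the projection to $\Sigma$ is a Riemannian submersion with totally geodesic fibers. By O'Neill's formula \cite[Chapter 9]{Be87}, the scalar curvature is
\[
s_\Sigma+2\kappa-|\mathcal A|^2,
\]
where $s_\Sigma$ is the scalar curvature of $\Sigma$, $\kappa$ is the Gauss curvature of the fiber, and $\mathcal A$ is the integrability tensor. We have $|\mathcal A|\leq Cr|da|$ and
\[
\kappa=\frac{u_\e'}{r\,u_\e^3}\geq0 .
\]
This completes the proof.
\end{proof}

By (ii), all these metrics define uniformly equivalent $L^p$ norms on differential forms.

\subsection{Spin$^c$ structures and a Hardy inequality}
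Fix a spin$^c$ structure $\s$ on $Y$, with spinor bundles $S^\pm$, determinant line bundle $L$, and Clifford multiplication for $\bar g$. For any other metric, we define the Clifford multiplication $\rho$ on the same bundles by composing with the positive symmetric endomorphism of $T^*Y$ that relates the two metrics. The Clifford multiplications for $g_\e$ and $g_0$ then agree on $\{r\geq2\e\}$. A metric and a unitary connection $B$ on $L$ determine a connection $\nabla_B$ on $S^\pm$ and a Dirac operator $D_B$. Fix a smooth reference connection $B_0$ on $L$ over all of $Y$.

\begin{lem}\label{Hardy}
Equip $Y^\circ$ with the metric $g_0$. If $\phi$ is a smooth section of $S^+$ over $Y^\circ$ with $\nabla_{B_0}\phi\in L^2$, then $\phi/r\in L^2$.
\end{lem}

\begin{proof}
For $x\in\Sigma$ and small $r>0$, let $\gamma_{x,r}\subset Y^\circ$ be the meridian of radius $r$ in the fiber over $x$. It lifts to a half circle in $X$ whose endpoints are exchanged by $\tau$, and this half circle shrinks to $x$ as $r\to0$. So the Levi-Civita holonomy of $g_0$ along $\gamma_{x,r}$ tends, up to conjugation, to
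\[
d\tau_x=\operatorname{diag}(1,1,-1,-1).
\]
The holonomy of $B_0$ tends to $1$, because $\gamma_{x,r}$ bounds a disk of area $O(r^2)$ in $Y$. Both limits are uniform in $x$.

The two preimages of $(d\tau_x,1)\in SO(4)\times U(1)$ in $\operatorname{Spin}^c(4)$ are $\pm e_3e_4$, and they square to $-1$. Therefore the eigenvalues of the holonomy of $\nabla_{B_0}$ on $S^+$ approach the set $\{\pm i\}$. For all $r$ less than some $r_0$, we can write them as $e^{it}$ with $\pi/4\leq|t|\leq\pi$. The length of $\gamma_{x,r}$ is at most $Cr$, so expansion in eigenfunctions along the loop gives
\[
\int_{\gamma_{x,r}}|\phi|^2\leq Cr^2\int_{\gamma_{x,r}}|\nabla_{B_0}\phi|^2 .
\]
Divide by $r^2$ and integrate over $x\in\Sigma$ and $0<r<r_0$. The set $\{r\geq r_0\}$ is compact, so the lemma follows.
\end{proof}

\section{Compactness theorem for invariant monopoles}

\subsection{Review of the Seiberg--Witten equations}
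We follow the conventions of \cite{Mo96}. For a metric and a real self-dual $2$-form $\mu$, the equations for a connection $B$ on $L$ and $\phi\in\Gamma(S^+)$ are
\begin{equation}\label{SW}
D_B\phi=0,\qquad \rho(F_B^+-i\mu)=\phi\phi^*-\tfrac12|\phi|^2 .
\end{equation}
If $s$ is the scalar curvature, the Weitzenb\"ock formula on $S^+$ is
\begin{equation}\label{Weitz}
D_B^*D_B=\nabla_B^*\nabla_B+\frac s4+\frac12\rho(F_B^+).
\end{equation}

Now let $\mu$ be a smooth $\tau$-invariant self-dual form on $X$. It descends to a bounded form on $Y^\circ$. We put
\[
\mu_\e=\psi_{2\e}\,\mu .
\]
This is a smooth form on $Y$. It is self-dual for $g_\e$ and is bounded independently of $\e$.

\begin{defn}\label{def singular}
A \emph{singular monopole} for $(\s,\mu)$ is a smooth solution $(B,\phi)$ of \eqref{SW} on $(Y^\circ,g_0)$ such that $\phi$ is bounded and
\[
B-B_0,\quad F_B,\quad \nabla_B\phi,\quad \phi/r
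\]
all belong to $L^2$.
\end{defn}

The pull-back of a singular monopole is an invariant solution on $X^\circ$. So the next theorem implies Theorem~\ref{main comparison}.

\subsection{Statement and proof of the compactness theorem}

\begin{thm}\label{compactness}
Suppose that the equations \eqref{SW} on $(Y,\s)$ have a solution for $(g_{\e_n},\mu_{\e_n})$, for a sequence $\e_n\to0$. Then there is a singular monopole for $(\s,\mu)$.
\end{thm}

\begin{proof}
Let $(B_n,\phi_n)$ be the solutions, and let $s_n$ be the scalar curvature of $g_{\e_n}$. From \eqref{SW} and \eqref{Weitz},
\[
\frac12d^*d|\phi_n|^2+|\nabla_{B_n}\phi_n|^2+\frac14|\phi_n|^4
=-\frac{s_n}{4}|\phi_n|^2-\frac12\langle\rho(i\mu_{\e_n})\phi_n,\phi_n\rangle .
\]
By Proposition~\ref{metrics}(iii), the right-hand side is at most $C|\phi_n|^2$. Evaluating at a maximum of $|\phi_n|$, and then integrating over $Y$, we get
\begin{equation}\label{bound phi}
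\|\phi_n\|_{L^\infty}\leq C,\qquad\|\nabla_{B_n}\phi_n\|_{L^2}\leq C .
\end{equation}
The curvature equation now bounds $F_{B_n}^+$ in $L^\infty$. Chern--Weil theory gives
\begin{equation}\label{bound F}
\|F_{B_n}\|_{L^2}^2=2\|F_{B_n}^+\|^2_{L^2}-4\pi^2c_1(\s)^2\leq C .
\end{equation}

Write $B_n=B_0+b_n$. After a gauge transformation, we may assume that $b_n$ is coclosed for the fixed metric $\bar g$ and that its $\bar g$-harmonic part lies in a fixed compact set. By \eqref{bound F} and Proposition~\ref{metrics}(ii), the sequence $b_n$ is bounded in $L^2_1(Y,\bar g)$.

On a relatively compact open subset of $Y^\circ$, the metric and the perturbation are $g_0$ and $\mu$ for all large $n$. The operator $d^{*_{\bar g}}\oplus d^{+_{g_0}}$ is elliptic there. Indeed, a decomposable anti-self-dual $2$-form is zero, so a $1$-form in the kernel of the symbol at $\xi\neq0$ is both parallel and $\bar g$-orthogonal to $\xi$. This operator maps $b_n$ to a sequence bounded in $L^\infty$. Hence $b_n$ is locally bounded in $L^p_1$ for all $p<\infty$. The equation
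\[
D_{B_0}\phi_n=-\tfrac12\rho(b_n)\phi_n
\]
gives the same bound for $\phi_n$. Elliptic bootstrapping then bounds all derivatives locally. A subsequence converges smoothly on compact subsets of $Y^\circ$ to a solution $(B,\phi)$, with $B=B_0+b$.

The spinor $\phi$ is bounded, and Fatou's lemma shows that $b$, $F_B$ and $\nabla_B\phi$ are in $L^2$. Consequently
\[
\nabla_{B_0}\phi=\nabla_B\phi-\tfrac12b\otimes\phi\in L^2 .
\]
Lemma~\ref{Hardy} gives $\phi/r\in L^2$. This completes the proof.
\end{proof}

\subsection{Harmonic spinors}
We also need a linear analog.

\begin{prop}\label{harmonic}
Suppose that $B_0$ is flat and $\sigma(Y)<0$. Then there is a non-zero smooth section $\phi$ of $S^+$ over $(Y^\circ,g_0)$ such that
\[
D_{B_0}\phi=0,\qquad\nabla_{B_0}\phi\in L^2,\qquad\phi/r\in L^2 .
\]
\end{prop}

\begin{proof}
For each metric $g_\e$, the index of $D_{B_0}$ is $-\sigma(Y)/8>0$. Choose $\phi_\e\in\Gamma(S^+)$ in its kernel with $\|\phi_\e\|_{L^2}=1$. By \eqref{Weitz} and Proposition~\ref{metrics}(iii), we have $\|\nabla_{B_0}\phi_\e\|_{L^2}\leq C$. Kato's inequality and the Sobolev inequality for $\bar g$ give $\|\phi_\e\|_{L^4}\leq C$. So by \eqref{cutoff} and H\"older's inequality,
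\[
\int_{\{r\leq2\delta\}}|\phi_\e|^2\leq C\delta .
\]
By elliptic estimates, a subsequence converges smoothly on compact subsets of $Y^\circ$ to a harmonic spinor $\phi$ as $\e\to0$. The last inequality shows that $\phi\neq0$. Fatou's lemma and Lemma~\ref{Hardy} give the remaining assertions.
\end{proof}

\section{A vanishing theorem from the K\"ahler structure}\label{sec Kahler}

In this section and the next, $(X,\tau)$ is a real K\"ahler surface with $\Sigma=X_\R\neq\emptyset$. If $g$ is a K\"ahler metric, so is $g+\tau^*g$. We may thus assume that $\tau$ is an isometry, and the preceding sections apply. The K\"ahler form satisfies $\tau^*\omega=-\omega$.

\subsection{Holomorphic forms and the real locus}
The map $\eta\mapsto\overline{\tau^*\eta}$ is an antilinear involution of $H^0(X;K_X)$. We call its fixed elements \emph{real}. They form a real vector space of dimension $p_g(X)$. If $\eta$ is real, then
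\[
\mu=\re\eta
\]
is closed, self-dual and $\tau$-invariant. The self-dual harmonic forms on $X$ are spanned by $\omega$ and the real parts of holomorphic $2$-forms. Taking invariant parts gives $b^+(Y)=p_g(X)$.

\begin{lem}\label{uniqueness}
Let $\mathcal M$ be a Hermitian holomorphic line bundle on $X$, and let $v$ be a holomorphic section of $\mathcal M$ over $X^\circ$. If $\int_{X^\circ}|v|/r^2<\infty$, then $v=0$.
\end{lem}

\begin{proof}
The section $v$ is integrable, and by \eqref{cutoff},
\[
\|\db(\psi_\delta v)\|_{L^1}\leq C\delta\int_{X^\circ}\frac{|v|}{r^2}\longrightarrow0 .
\]
Thus $\db v=0$ on $X$ in the sense of distributions, and $v$ extends holomorphically to $X$. The function $r^{-2}$ has infinite integral on every neighborhood of a point of $X_\R$. By continuity, $v$ vanishes at every point of $X_\R$.

Near such a point there are holomorphic coordinates in which $\tau$ is complex conjugation and $X_\R$ is $\R^2\subset\C^2$. A holomorphic function that vanishes on an open subset of $\R^2$ has zero Taylor series there. Since $X$ is connected, $v=0$.
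\end{proof}

\begin{lem}\label{closed}
Let $\mu=\re\eta$ with $\eta$ real. If $b$ is a smooth $1$-form on $Y^\circ$ with $b,db\in L^2$, then $\int_{Y^\circ}db\wedge\mu=0$.
\end{lem}

\begin{proof}
By Stokes' theorem,
\[
\int\psi_\delta\,db\wedge\mu=-\int d\psi_\delta\wedge b\wedge\mu .
\]
The form $\mu$ is bounded and $\|d\psi_\delta\|_{L^2}\leq C$ by \eqref{cutoff}. So the right-hand side is bounded by $C\|b\|_{L^2(\{r\leq2\delta\})}$, which tends to zero.
\end{proof}

In particular, $\mu$ is a closed current on $Y$ and has a class $[\mu]\in H^2(Y;\R)$. For a singular monopole, Lemma~\ref{closed} applied to $B-B_0$ gives
\begin{equation}\label{CW}
\int_{Y^\circ}iF_B\wedge\mu=2\pi\,c_1(\s)\cdot[\mu].
\end{equation}

\subsection{Spinors on the complement of the real locus}
We recall the K\"ahler form of the equations from \cite[Chapter 7]{Mo96}. On $X^\circ$, the pull-back of $\s$ differs from the canonical spin$^c$ structure by a Hermitian line bundle $E\to X^\circ$. Thus
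\[
\pi^*S^+=E\oplus(\Lambda^{0,2}\otimes E),\qquad\pi^*L=K_X^{-1}\otimes E^2 .
\]
We write $\phi=(\alpha,\beta)$. A connection $B$ on $L$ and the Chern connection on $K_X$ determine a connection $A$ on $E$, and $\nabla_B$ preserves the splitting. We have
\[
D_B\phi=\sqrt2\,(\db_A\alpha+\db_A^*\beta),\qquad F_B^{0,2}=2F_A^{0,2}.
\]
The $(0,2)$-part of the curvature equation in \eqref{SW} is
\begin{equation}\label{02}
F_B^{0,2}-i\mu^{0,2}=\tfrac12\bar\alpha\beta .
\end{equation}
The bundle $E$ and the connection $A$ are only used over $X^\circ$.

\begin{prop}\label{parts}
Let $(B,\phi)$ be smooth on $Y^\circ$. Suppose that $D_B\phi=0$, that $\nabla_B\phi$ and $\phi/r$ are in $L^2$, and that $|F_B||\phi|^2$ is integrable. Then
\[
\int_{X^\circ}|\db_A\alpha|^2=-\frac12\int_{X^\circ}\langle F_B^{0,2},\bar\alpha\beta\rangle .
\]
\end{prop}

\begin{proof}
The Dirac equation says $\db_A\alpha=-\db_A^*\beta$. Since $\psi_\delta$ has compact support in $X^\circ$,
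\begin{align*}
\int\psi_\delta|\db_A\alpha|^2
&=-\int\langle\db_A(\psi_\delta\db_A\alpha),\beta\rangle\\
&=-\int\psi_\delta\langle F_A^{0,2}\alpha,\beta\rangle-\int\langle\db\psi_\delta\wedge\db_A\alpha,\beta\rangle .
\end{align*}
By \eqref{cutoff}, the last integral is bounded by
\[
C\,\|\nabla_B\phi\|_{L^2}\,\|\phi/r\|_{L^2(\{r\leq2\delta\})},
\]
which tends to zero with $\delta$. The other two integrals converge by dominated convergence.
\end{proof}

\subsection{Proof of Theorem~\ref{main vanishing}}
We prove a more precise statement, which is also needed for Theorem~\ref{main symplectic}.

\begin{thm}\label{no solution}
Let $\eta\neq0$ be a real holomorphic $2$-form and put $\mu=\re\eta$. If
\[
c_1(\s)\cdot[\mu]\geq0,
\]
then for all sufficiently small $\e$, the equations \eqref{SW} on $(Y,\s)$ have no solution for $(g_\e,\mu_\e)$.
\end{thm}

\begin{proof}
Suppose otherwise. By Theorem~\ref{compactness}, there is a singular monopole $(B,\phi)$ for $(\s,\mu)$. It satisfies the hypotheses of Proposition~\ref{parts}. Substituting \eqref{02} for $\bar\alpha\beta$, we obtain
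\[
\int_{X^\circ}\left(|\db_A\alpha|^2+|F_B^{0,2}|^2\right)=\re\int_{X^\circ}\langle F_B^{0,2},i\mu^{0,2}\rangle .
\]
The forms $-iF_B$ and $\mu$ are real, and $\mu$ is self-dual with no $(1,1)$-part. Hence the right-hand side equals
\[
\frac12\int_{X^\circ}(-iF_B)\wedge\mu=-\int_{Y^\circ}iF_B\wedge\mu=-2\pi\,c_1(\s)\cdot[\mu]\leq0,
\]
where we used \eqref{CW}. Therefore $F_B^{0,2}=0$.

Since $\mu^{0,2}=\bar\eta/2$, equation \eqref{02} becomes $\bar\alpha\beta=-i\bar\eta$. It follows that
\[
|\eta|=|\alpha||\beta|\leq\tfrac12|\phi|^2\qquad\text{on }X^\circ .
\]
As $\phi/r\in L^2$, we get $\int|\eta|/r^2<\infty$. Lemma~\ref{uniqueness} gives $\eta=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main vanishing}]
Since $p_g(X)\geq1$, there is a non-zero real holomorphic $2$-form $\eta$. After replacing $\eta$ by $-\eta$ if necessary, Theorem~\ref{no solution} applies to the given $\s$. So there is a pair $(g_\e,\mu_\e)$ with no solution, either reducible or irreducible.

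If $b^+(Y)\geq2$, this pair computes the Seiberg--Witten invariant, which is therefore zero. For the Bauer--Furuta invariant \cite{BF04}, we have shown that the monopole map of $g_\e$ omits an $S^1$-fixed point of its target. Its stable cohomotopy class is then trivial; compare \cite{IL03}.
\end{proof}

\section{Constraints on the topology of the quotient}

\subsection{Proof of Theorem~\ref{main signature}}
The normal bundle of $X_\R$ is $i\,TX_\R$, so the self-intersection number of $X_\R$ is $-\chi(X_\R)$. The $G$-signature theorem gives
\[
2\sigma(Y)=\sigma(X)-\chi(X_\R).
\]
Thus the two inequalities in the statement are equivalent.

\begin{proof}[Proof of Theorem~\ref{main signature}]
Since the intersection form is even and unimodular, an integral lift of $w_2(Y)$ is divisible by $2$ modulo torsion. So $Y$ has a spin$^c$ structure $\s$ with torsion first Chern class, and we may take $B_0$ to be flat.

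Suppose that $\sigma(Y)<0$, and let $\phi=(\alpha,\beta)\neq0$ be given by Proposition~\ref{harmonic}. We have $F_A^{0,2}=0$, so $E$ is a holomorphic line bundle on $X^\circ$. Proposition~\ref{parts} and the Dirac equation give
\[
\db_A\alpha=0,\qquad\db_A^*\beta=0 .
\]
That is, $\alpha$ is a holomorphic section of $E$, and $\bar\beta$ is a holomorphic section of $K_X\otimes E^{-1}$.

The flat bundle $L$ pulls back to a flat Hermitian line bundle $\pi^*L$ on all of $X$. Therefore the squares of these two bundles,
\[
E^2=K_X\otimes\pi^*L\qquad\text{and}\qquad(K_X\otimes E^{-1})^2=K_X\otimes\pi^*L^{-1},
\]
extend to Hermitian holomorphic line bundles on $X$. Since $\phi/r\in L^2$, Lemma~\ref{uniqueness} applies to $\alpha^2$ and to $\bar\beta^2$. Hence $\phi=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{main symplectic}}
Let $\Omega$ be a symplectic form on $Y$ with canonical class $K$. The canonical spin$^c$ structure has $c_1=-K$. We use the following two results.
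\begin{itemize}
\item[(a)] (Taubes \cite{Ta94}; see also \cite[Chapter 13]{MS17}.) If $b^+(Y)\geq2$, the Seiberg--Witten invariant of the canonical spin$^c$ structure is $\pm1$. If $b^+(Y)=1$, the same holds in the chamber containing the perturbations $-t\Omega$ with $t\gg0$.
\item[(b)] (Liu \cite{Li96}.) A minimal closed symplectic $4$-manifold with $K^2<0$ or $K\cdot[\Omega]<0$ is rational or ruled.
\end{itemize}
When $b^+(Y)=1$, we call the component of $\{x\in H^2(Y;\R)\mid x^2>0\}$ containing $[\Omega]$ the forward cone. For a metric $g'$, let $\omega_{g'}$ be the self-dual harmonic form of $L^2$ norm one whose class is in the forward cone. The chamber in (a) consists of the pairs $(g',\mu')$ with
\begin{equation}\label{chamber}
2\pi K\cdot[\omega_{g'}]-\int_Y\mu'\wedge\omega_{g'}>0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main symplectic}]
Theorem~\ref{main vanishing} and (a) imply that $b^+(Y)=p_g(X)=1$. Let $\nu$ be the real part of a real holomorphic $2$-form, normalized so that $\int_Y\nu\wedge\nu=1$ and $[\nu]$ is in the forward cone.

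We first show that
\begin{equation}\label{period}
\|\omega_{g_\e}-\nu\|_{L^2}\longrightarrow0\qquad(\e\to0).
\end{equation}
By Lemma~\ref{closed}, $\nu$ is a closed $L^2$ form on $Y$. Its Hodge decomposition for $g_\e$ is $\nu=\nu_\e^++\nu_\e^-+e_\e$, where $\nu_\e^\pm$ are the self-dual and anti-self-dual harmonic parts and $e_\e$ is exact. The form $\nu$ is bounded, and it is $g_\e$-self-dual outside $\{r\leq2\e\}$. So, with norms taken in $g_\e$,
\[
\|\nu_\e^+\|^2+\|\nu_\e^-\|^2+\|e_\e\|^2=1+o(1),\qquad\|\nu_\e^+\|^2-\|\nu_\e^-\|^2=[\nu]^2=1 .
\]
Thus $\nu_\e^-\to0$, $e_\e\to0$ and $\|\nu_\e^+\|\to1$. Since $\nu_\e^+$ is a positive multiple of $\omega_{g_\e}$, we obtain \eqref{period}.

Suppose that $Y$ is not a rational or ruled surface or a blow-up of one. Blow down disjoint exceptional spheres $E_1,\dots,E_m$ to reach a minimal model, so that $K=K_{\min}+\sum E_j$. By (b), $K_{\min}$ lies in the closure of the forward cone. Hence $K_{\min}\cdot[\nu]\geq0$. The reflection in each $E_j$ is induced by an orientation-preserving diffeomorphism and preserves the forward cone. Pulling back $\Omega$ by some of these diffeomorphisms, we can change the signs of the $E_j$ in $K$ at will. So we may assume that
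\[
K\cdot[\nu]\geq0 .
\]

Let $\s$ be the canonical spin$^c$ structure, and put $\mu=-\nu$. Then $c_1(\s)\cdot[\mu]=K\cdot[\nu]\geq0$. By Theorem~\ref{no solution}, there is no solution for $(g_\e,\mu_\e)$ when $\e$ is small. On the other hand, by \eqref{period}, the left-hand side of \eqref{chamber} for this pair tends to $2\pi K\cdot[\nu]+1>0$. This contradicts (a) and completes the proof.
\end{proof}

\section{Symplectic structures on branched covering spaces}

We construct the examples of Theorem~\ref{main example} as symplectic sums in the sense of Gompf \cite{Go95}. The gluing does not respect the elliptic fibrations, as in the examples of Gompf--Mrowka \cite{GM93}. We use the following fact \cite[Theorem 8.3.5]{GS99}: for an elliptic surface with a cusp fiber, the diffeomorphism type of a logarithmic transform along a regular fiber depends only on the multiplicity. In particular, multiplicity one returns the original manifold. Here the multiplicity is the degree with which the boundary of the new meridian disk projects to a small circle in the base.

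\begin{proof}[Proof of Theorem~\ref{main example}]
Let $W=E(n)$ be a projective elliptic surface with a section and a cusp fiber. Let $\omega_W$ be a K\"ahler form and $T$ a regular fiber. Choose coordinates $x,y\in\R/2\pi\Z$ on $T$ in which $\omega_W|_T=\lambda\,dx\wedge dy$ for a constant $\lambda>0$.

The fibration trivializes the normal bundle of $T$. Twist this trivialization by the map $e^{iy}\colon T\to S^1$. The symplectic neighborhood theorem, applied to the twisted trivialization, gives a neighborhood $T\times D^2$ on which
\[
\omega_W=\lambda\,dx\wedge dy+\varrho\,d\varrho\wedge dt ,
\]
where $(\varrho,t)$ are polar coordinates on $D^2$. Because of the twist, a $y$-circle with $\varrho>0$ projects with degree $\pm1$ around the image of $T$ in the base.

Fix a small $\varrho_0>0$ and put $z=(\varrho^2-\varrho_0^2)/2$. For small $z_0>0$, consider the collar $U=\{|z|<z_0\}$. On $U$ we have $\omega_W=\lambda\,dx\wedge dy+dz\wedge dt$. The involution
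\[
\iota(x,y,z,t)=(x,-y,-z,t)
\]
of $U$ exchanges its two ends and satisfies $\iota^*\omega_W=-\omega_W$.

Let $Z=W\setminus\{z\leq-z_0\}$. Define $X_n$ by gluing $(Z,\omega_W)$ to $(Z,-\omega_W)$ along $U$ using $\iota$. This is a closed symplectic manifold. The space $Z$ is simply connected, since $W$ is simply connected and the section provides a disk bounded by a meridian of $T$. By van Kampen's theorem, $X_n$ is simply connected.

Let $\tau$ exchange the two copies of $Z$. It is well defined because $\iota^2=1$, it reverses the symplectic form, and it acts on the common collar as $\iota$. Its fixed set consists of the two tori
\[
\{z=0,\ y=0\}\quad\text{and}\quad\{z=0,\ y=\pi\}.
\]
The quotient of the annulus $\{(y,z)\mid|z|\leq z_0/2\}$ by $(y,z)\mapsto(-y,-z)$ is a disk bounded by a $y$-circle. Therefore $X_n/\tau$ is obtained from $W\setminus\{z<z_0/2\}$ by attaching $T^2\times D^2$ so that a $y$-circle bounds a meridian disk. This is a logarithmic transform of $W$ of multiplicity one. Hence $X_n/\tau\cong E(n)$.
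\end{proof}

\section{Conjectures}

Theorem~\ref{main vanishing} and the expected relation between the Donaldson and Seiberg--Witten invariants suggest the following.

\begin{conj}
If $(X,\tau)$ is a real K\"ahler surface with $X_\R\neq\emptyset$ and $p_g(X)\geq2$, then the Donaldson invariants of $X/\tau$ vanish.
\end{conj}

Our three results on $Y$ are the conclusions one would draw from a metric of positive scalar curvature. The spin examples of \cite{FS96} have non-zero signature and so admit no such metric. In the non-spin case, its existence would follow from Akbulut's conjecture.

\begin{ques}
Let $(X,\tau)$ be a real K\"ahler surface with $X_\R\neq\emptyset$. If $X/\tau$ is simply connected and not spin, does it admit a metric of positive scalar curvature?
\end{ques}

\end{document}
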